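\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\numberwithin{equation}{section}
\usepackage[colorlinks, citecolor=blue, linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Riem}{\operatorname{Riem}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cS}{\mathfrak S}
\newcommand{\cR}{\mathfrak R}
\newcommand{\cF}{\mathfrak F}
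\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\,\mathrm dV}

\title[Infima of quadratic curvature functionals]
{Infima of quadratic curvature functionals on four-manifolds: collapse and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the infimum of the $L^2$ norm of the Riemann tensor, and of the
Ricci tensor, on all the standard simply connected four-manifolds
\[
 j\CP\#k\CPb,\qquad aK3\#b(\Sp^2\times\Sp^2).
\]
Both infima equal the lower bounds given by the Gauss--Bonnet and signature
formulas. The main step is an approximate converse to the Hitchin--Thorpe
inequality: such a manifold carries unit-volume metrics with arbitrarily small
Ricci curvature if and only if $2\chi\geq3|\tau|$. It follows that on these
manifolds every minimizer of the $L^2$ norm of the curvature is either Einstein,
or scalar-flat and half conformally flat. When the signature is divisible by
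four, we compute the infimum of every positive definite quadratic curvature
functional. Finally, the results on the Riemann and Ricci tensors extend to
every inessential four-manifold, with arbitrary fundamental group, after
sufficiently many connected sums with $\CP$ and $\CPb$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the minimization problem for the quadratic curvature
functionals
\[
 \cR^2(g)=\int_M|\Riem_g|^2\dv_g,\qquad
 \cF_t^2(g)=\int_M\bigl(|\Ric_g|^2+tS_g^2\bigr)\dv_g,\quad t\in\R,
\]
in dimension four, where they are scale invariant. Berger proposed the
minimizers of $\cR^2$, now called \emph{optimal metrics}, as an answer to Thom's
question on the best metric of a manifold, and $\inf\cR^2$ as a basic smooth
invariant; see \cite{Berger,LeBrun04}. Two problems arise: to compute the
infimum, and to identify the metrics which can attain it.

Unless otherwise stated, four-manifolds are smooth, closed, connected and
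oriented. We write $S_g$ for the scalar curvature, $E_g=\Ric_g-\frac14S_gg$ for
the traceless Ricci tensor, and $W_g=W^+_g+W_g^-$ for the Weyl tensor. All norms
are tensor norms. With $\chi$ and $\tau$ the Euler characteristic and the
signature, we set
\[
 \delta(M)=2\chi(M)-3|\tau(M)|.
\]
The Gauss--Bonnet and signature formulas (see \cite{Besse}) give
\begin{align}
 \cR^2(g)&=32\pi^2\chi+4\int_M|E_g|^2\dv_g
          =32\pi^2\chi+4\cF^2_{-1/4}(g),\label{eq:R}\\
 \cF_t^2(g)&=\int_M\Bigl(|E_g|^2+\bigl(t+\tfrac14\bigr)S_g^2\Bigr)\dv_g
 \label{eq:FE}\\
 &=-8\pi^2(2\chi\pm3\tau)
   +\int_M\Bigl(|W_g^\pm|^2+\bigl(t+\tfrac13\bigr)S_g^2\Bigr)\dv_g.
 \label{eq:FW}
\end{align}
Up to a positive factor and a topological constant, every functional
$\int(\alpha|W|^2+\beta|E|^2+\gamma S^2)$ with $\alpha,\beta,\gamma>0$ is equal
to $\cF_t^2$ for some $t>-1/3$. The identities above imply
\begin{equation}\label{eq:lower}
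 \cF_t^2(g)\geq8\pi^2\max\{0,-\delta(M)\}\qquad\text{for }t\geq-\tfrac14.
\end{equation}
For $t=-1/4$ this contains the Hitchin--Thorpe inequality $\delta(M)\geq0$ for
Einstein manifolds.

The limiting functional $\cS^2=\int S^2$ has been studied by Catino, Mastrolia
and Monticelli \cite{CMM2023,CMM}, who obtain rigidity theorems and examples for
its complete critical metrics. On a closed four-manifold the critical metrics of
$\cS^2$ are Einstein or scalar-flat \cite[Proposition~3.1]{CMM}. That argument
does not apply to $\cR^2$ or $\cF_t^2$, whose Euler--Lagrange equations contain
the Bach tensor. We shall recover the dichotomy for minimizers by computing the
infimum.

We call $M$ \emph{standard} if, for one of its orientations, it is diffeomorphic
to
\[
 j\CP\#k\CPb\qquad\text{or}\qquad aK3\#b(\Sp^2\times\Sp^2),
 \qquad j,k,a,b\geq0,
\]
the empty sum being $\Sp^4$. By the theorems of Freedman and Donaldson, every
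simply connected nonspin four-manifold is homeomorphic to a standard one. In the
spin case the same assertion is the $11/8$ conjecture; see \cite{GS}. We say
that $M$ \emph{collapses with bounded Ricci curvature} if it has metrics with
$|\Ric|\leq1$ and arbitrarily small volume. Equivalently, it has unit-volume
metrics with arbitrarily small Ricci curvature. The closest earlier results are
the following:
\begin{itemize}
\item Einstein metrics realize \eqref{eq:lower} for $t=-1/4$. They exist on
$\Sp^4$, $K3$ and the del Pezzo surfaces, and Broder and Lafuente \cite{BL} have
recently constructed them on the connected sums of $\Sp^2\times\Sp^2$. For
$t>-1/4$, only the Ricci-flat ones realize \eqref{eq:lower}.
\item Scalar-flat anti-self-dual metrics realize \eqref{eq:lower}. They exist on
$K3$, on $k\CPb$ for $k\geq5$, and on $\CP\#k\CPb$ for $k\geq10$, and in no
other simply connected homeomorphism type \cite{LeBrun04,RS,LM}.
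\item LeBrun proved that relatively minimal elliptic surfaces collapse with
bounded Ricci curvature \cite{LeBrun99}. He deduced the value of $\inf\cR^2$ on
$j\CP\#k\CPb$ for $k\geq9j>0$, and the nonexistence of optimal metrics when, in
addition, $j\geq2$ \cite[Theorem~C]{LeBrun04}.
\item For general smooth structures \eqref{eq:lower} is not sharp. By
Seiberg--Witten theory, $\inf\cF_0^2=8\pi^2(c_1^2(X)+k)$ on the $k$-fold blow-up
of a minimal surface $X$ of general type \cite{LeBrun01}.
\end{itemize}

Our first result shows that, on standard manifolds, the Hitchin--Thorpe
inequality is the only obstruction to making the Ricci tensor uniformly small.

\begin{theorem}\label{thm:collapse}
A standard four-manifold $M$ collapses with bounded Ricci curvature if and only
if $2\chi(M)\geq3|\tau(M)|$.
\end{theorem}

This determines the infimum on both sides of the Hitchin--Thorpe line.

\begin{theorem}\label{thm:inf}
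Let $M$ be a standard four-manifold. Then, for every $t\geq-1/4$,
\begin{equation}\label{eq:inf}
 \inf_g\cF_t^2(g)=8\pi^2\max\{0,\,3|\tau(M)|-2\chi(M)\}.
\end{equation}
In particular,
\[
 \inf_g\cR^2(g)=32\pi^2\max\{\chi(M),\,3|\tau(M)|-\chi(M)\}.
\]
If $\delta(M)\leq0$, then \eqref{eq:inf} holds for every $t>-1/3$.
\end{theorem}

The right-hand sides are lower bounds for every smooth structure. Thus the
standard structure has the least curvature in its homeomorphism type. The
theorem does not produce Einstein metrics, but it shows that their existence on
a standard manifold with $\delta\geq0$ can never be excluded by a lower bound
for $\int|E|^2$, which is how the Seiberg--Witten obstructions work. For
minimizers we obtain the following rigidity statement.

\begin{corollary}\label{cor:optimal}
Let $M$ be a standard four-manifold, oriented so that $\tau(M)\leq0$.
\begin{enumerate}[label=\textup{(\roman*)}]
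\item If $\delta(M)\geq0$, every optimal metric on $M$ is Einstein.
\item If $\delta(M)\leq0$, every optimal metric on $M$ is scalar-flat and
anti-self-dual. In this case an optimal metric exists if and only if $M$ is
$K3$, or $k\CPb$ with $k\geq5$, or $\CP\#k\CPb$ with $k\geq10$.
\end{enumerate}
\end{corollary}

The remaining case is $\delta(M)>0$ and $-1/3<t<-1/4$. Here the infimum is
negative, and the minimizing sequences we construct have hyperbolic pieces.

\begin{theorem}\label{thm:hyperbolic}
Let $M$ be a standard four-manifold with $\delta(M)>0$ and
$\tau(M)\equiv0\pmod4$. Then, for $-1/3<t<-1/4$,
\[
 \inf_g\cF_t^2(g)=24\pi^2(4t+1)\,\delta(M).
\]
\end{theorem}

In particular, the infimum of every positive definite quadratic functional is
determined on all standard spin manifolds. When $4$ does not divide $\tau$, we
prove the formula of Theorem~\ref{thm:hyperbolic} only up to a universal
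additive error (Remark~\ref{rem:error}), and the exact value is left open.

Finally, we allow arbitrary fundamental groups and smooth structures. Recall
that $M$ is \emph{inessential} if its fundamental class has zero image in
$H_4(\pi_1(M);\Z)$. This is automatic when $\pi_1(M)$ is trivial, cyclic, free,
or the fundamental group of a surface.

\begin{theorem}\label{thm:stable}
For every inessential four-manifold $M$ there is an integer $n_0$ such that the
conclusions of Theorems~\ref{thm:collapse} and~\ref{thm:inf} hold for
$M\#j\CP\#k\CPb$ whenever $j,k\geq n_0$.
\end{theorem}

Some assumption on $M$ is necessary. If $M$ has positive simplicial volume, none
of these connected sums collapses with bounded Ricci curvature \cite{Gromov}.

The difficulty in Theorem~\ref{thm:collapse} is that a connected sum lowers
$2\chi\pm3\tau$ by four, and its neck carries a definite amount of Ricci
curvature. We replace it by a sum along short circles. This operation costs no
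curvature in the limit, is additive in $\chi$ and $\tau$, and changes the
connected sum only by an $\Sp^2$-bundle over $\Sp^2$. Seven explicit building
blocks then generate the whole Hitchin--Thorpe region.

Several ingredients have earlier sources. Collapse along circles goes back to
\cite{Gromov,CG}, and connected sums of collapsing structures are studied in
\cite{Gromov,PP}. Gravitational instantons were inserted in collapsed circle
bundles by Anderson \cite{Anderson} and Foscolo \cite{Foscolo}. Kummer-type
quotients are used in \cite{LeBrun99,LeBrun04}, and almost Einstein
desingularizations of quotients of the round $\Sp^4$ appear in \cite{Ozuch}. The
realization of fundamental groups in Section~\ref{sec:stable} is modelled on
Gompf's construction \cite{Gompf}.

Section~\ref{sec:gluing} contains the gluing lemmas and
Section~\ref{sec:blocks} the building blocks. Theorems~\ref{thm:collapse}
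and~\ref{thm:inf} and Corollary~\ref{cor:optimal} are proved in
Section~\ref{sec:main}. Sections~\ref{sec:hyperbolic} and~\ref{sec:stable}
contain the proofs of Theorems~\ref{thm:hyperbolic} and~\ref{thm:stable}.

\section{Gluing constructions}\label{sec:gluing}

We write $\Sp^1=\R/2\pi\Z$, with coordinate $\phi$. We denote by $B$ the closed
unit ball of $\R^3$, and by $g_0$ the Euclidean metric in any dimension.

\subsection{Collapsed circle bundles}

\begin{lemma}\label{lem:thin}
Let $Q\to Y$ be a principal circle bundle, with connection form $\theta$, over a
compact three-manifold with possibly empty boundary. Suppose that, as
$\eps\to0$, the metrics $h_\eps$ and the functions $f_\eps$ on $Y$ converge in
$C^2$ to a metric $h$ and to a positive function $f$. Then the metrics
$h_\eps+\eps^2f_\eps^2\theta^2$ on $Q$ have uniformly bounded curvature and
volume $O(\eps)$.
\end{lemma}

\begin{proof}
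The volume is $2\pi\eps\int_Yf_\eps\dv_{h_\eps}$. Locally $\theta=d\phi+A$,
where $A$ is a one-form on $Y$. In the coordinate $z=\eps\phi$ the metric reads
$h_\eps+f_\eps^2(dz+\eps A)^2$. Its coefficients are independent of $z$ and
converge in $C^2$ to those of $h+f^2dz^2$.
\end{proof}

\subsection{Insertion of ALE spaces}

An oriented complete four-manifold $(N,g_N)$ is \emph{ALE} if it has finitely
many ends, each identified, preserving the orientation, with the exterior of a
ball in some $\R^4/\Gamma$, in such a way that
\[
 \partial^m(g_N-g_0)=o(|y|^{-m})\quad\text{as }|y|\to\infty,\qquad m=0,1,2.
\]
Here $\Gamma\subset SO(4)$ is finite, possibly trivial, and acts freely on
$\Sp^3$. We use the following examples.
\begin{itemize}
\item The Eguchi--Hanson space $N_1$ and the Gibbons--Hawking space $N_3$ are
Ricci-flat and anti-self-dual \cite{EGH,Kronheimer}. They are the minimal
resolutions of $\C^2/\{\pm1\}$ and of $\C^2/\langle\diag(i,-i)\rangle$, and the
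resolution maps give the coordinates at infinity. The space $N_m$ is simply
connected, has Euler characteristic $m+1$, and has a negative definite
intersection form of rank $m$. The diagonal torus of $U(2)$ acts on it smoothly.
\item The space $N_1$ has a free, orientation-preserving isometric involution
commuting with the action of $SU(2)$. The quotient $N_0$ is Ricci-flat and ALE
with $\Gamma=\langle\diag(i,i)\rangle$, and $SU(2)$ acts in the standard way at
infinity \cite{Suvaina}. One has $\chi(N_0)=1$, and $\pi_1(N_0)=\Z_2$ is
generated by a loop in the end.
\item The Burns metric on $\CPb\setminus\{\mathrm{pt}\}$ is scalar-flat and
anti-self-dual \cite{LeBrun88}. The neck $(1+|y|^{-2})^2g_0$ on
$\R^4\setminus\{0\}$ is scalar-flat and conformally flat, with two ends. In both
cases $\Gamma$ is trivial.
\end{itemize}

\begin{lemma}\label{lem:ale}
Let $(X,g)$ be an oriented, possibly disconnected, Riemannian four-orbifold with
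isolated singularities, and let $(N,g_N)$ be ALE. For each end of $N$ choose a
point $p\in X$ modelled on the same $\R^4/\Gamma$, these points being distinct.
For every $\eta>0$, one can replace balls of radius less than $\eta$ about these
points by a region of volume less than $\eta$, consisting of
\begin{enumerate}[label=\textup{(\roman*)}]
\item a homothetic copy of $N$ with its ends truncated, and
\item for each point $p$, an annulus on which
\[
 |\Riem|\leq|\Riem_g|(p)+\eta,\qquad |\Ric|\leq|\Ric_g|(p)+\eta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first make $g$ flat near $p$. In oriented normal coordinates $x$, with
$r=|x|$, the tensor $v=g-g_0$ satisfies $|\partial^mv|\leq Cr^{2-m}$ for
$m=0,1,2$. Let $\zeta:\R\to[0,1]$ be smooth, equal to one on $(-\infty,1]$ and
to zero on $[2,\infty)$. For small $\rho>0$ put
\[
 \psi=\zeta\Bigl(\frac{\log r}{\log\rho}\Bigr),\qquad g'=g_0+\psi v.
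\]
Then $g'=g$ for $r\geq\rho$ and $g'=g_0$ for $r\leq\rho^2$. Since
$r|\partial\psi|+r^2|\partial^2\psi|\leq C/|\log\rho|$, on $\{r\leq\rho\}$ we
have
\[
 g'-g_0=O(\rho^2),\qquad \partial g'=O(\rho),\qquad
 \partial^2g'=\psi\,\partial^2g+O(|\log\rho|^{-1}).
\]
The coordinate formula for the curvature now gives
\[
 \Riem_{g'}=\psi\Riem_g(p)+o(1),\qquad \Ric_{g'}=\psi\Ric_g(p)+o(1),
\]
uniformly on $\{r\leq\rho\}$ as $\rho\to0$.

Next fix $\rho$ small. In the coordinates $x=\lambda y$, the metric
$\lambda^2g_N$ converges to $g_0$ in $C^2$ on $\{\rho^2/2\leq r\leq\rho^2\}$ as
$\lambda\to0$. Interpolating there with a fixed cutoff produces curvature
tending to zero. For small $\lambda$ the whole inserted region has volume
$O(\rho^4)$.
\end{proof}

\subsection{Sums along short circles}

An \emph{$\eps$-tube} in $(M,g)$ is an orientation-preserving isometric
embedding of
\[
 (\Sp^1\times B,\ \eps^2d\phi^2+g_0)
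\]
whose core $\Sp^1\times\{0\}$ is null-homotopic in $M$. Suppose that, for every
sufficiently small $\eps>0$, the manifold $M$ carries a metric $g_\eps$ with an
$\eps$-tube. We call $M$ a \emph{block of type}~I if these metrics can be chosen
so that, as $\eps\to0$,
\begin{equation}\label{eq:I}
 \sup_M|\Ric_{g_\eps}|=O(1),\qquad \vol_{g_\eps}(M)\to0.
\end{equation}
We call it a \emph{block of type}~II if they can be chosen so that
\begin{equation}\label{eq:II}
 \int_M\bigl(|E_{g_\eps}|^2+|W^+_{g_\eps}|^2\bigr)\dv_{g_\eps}\to0.
\end{equation}
Type~I does not depend on the orientation of $M$.

Let $M$ be simply connected and spin. A tube is \emph{periodic} if a parallel
oriented orthonormal frame along its core lifts to a closed loop in the spin
structure of $M$, and \emph{antiperiodic} otherwise. We call a block periodic,
or antiperiodic, if its metrics can be chosen with tubes of that kind for all
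small $\eps$.

\begin{lemma}\label{lem:sum}
Let $M_1$ and $M_2$ be blocks of the same type. Then the following manifolds are
blocks of that type:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $M_1\#M_2\#\CP\#\CPb$, if $M_1$ has $\CP$ or $\CPb$ as a connected summand;
\item $M_1\#M_2\#(\Sp^2\times\Sp^2)$, if $M_1$ and $M_2$ are periodic; this
block is again periodic;
\item $M_1\#M_2\#\CP\#\CPb$, if $M_1$ is periodic and $M_2$ is antiperiodic.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1.} Let $Y=B\#B\cong[0,1]\times\Sp^2$ be the interior connected sum
of two balls. Fix a metric $h$ on $Y$ which agrees near $\partial Y$ with the
Euclidean metrics of the two balls, and whose interior contains an isometric
copy of $B$. Remove the interiors of the two $\eps$-tubes and insert
\[
 (\Sp^1\times Y,\ \eps^2d\phi^2+h).
\]
This gives a smooth metric on an oriented manifold $M$. The inserted region has
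bounded curvature and volume $O(\eps)$, so \eqref{eq:I} and \eqref{eq:II} are
both preserved.

The inserted region contains an isometric copy of $\Sp^1\times B$. Its core is
freely homotopic to a circle $\Sp^1\times\{\xi\}$, $\xi\in\partial B$, on the
boundary of the tube of $M_1$. This circle is null-homotopic in $M_1$. By
general position it is also null-homotopic in the complement of the open tube.
Hence $M$ has an $\eps$-tube.

\medskip
\textit{Step 2.} We identify $M$; compare \cite[Section~5.2]{GS}. Homotopic
embedded circles in a four-manifold are isotopic. Thus we may write
$M_i=M_i\#\Sp^4$, with the core a standard circle in the summand $\Sp^4$. The
complement of the open tube is then $M_i\#(D^2\times\Sp^2)$. By uniqueness of
tubular neighborhoods, the two parametrizations of its boundary differ by a map
$(\phi,\xi)\mapsto(\phi,A(\phi)\xi)$ with $A(\phi)\in O(3)$. The two copies of
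$D^2\times\Sp^2$ are therefore glued by a map of sphere bundles, and
\[
 M\cong M_1\#M_2\#P,
\]
where $P$ is an $\Sp^2$-bundle over $\Sp^2$. Thus $P$ is $\Sp^2\times\Sp^2$ or
$\CP\#\CPb$. These two manifolds become diffeomorphic after a connected sum with
either $\CP$ or $\CPb$. This proves~(i).

\medskip
\textit{Step 3.} If $M_i$ is simply connected and spin, so is the complement of
its tube, which therefore has a unique spin structure. The manifold
$\Sp^1\times Y$ has exactly two spin structures, and so does each of its
boundary components. They are distinguished by whether a $\phi$-invariant frame
along a circle $\Sp^1\times\{y\}$ lifts to a closed loop. It follows that $M$ is
spin exactly when the two tubes are of the same kind, and in that case the new
tube is also of that kind. Since $M$ is spin if and only if
$P=\Sp^2\times\Sp^2$, this proves (ii) and (iii).
\end{proof}

\section{Explicit building blocks}\label{sec:blocks}

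To recognize diffeomorphism types we use the classification of circle actions by
Fintushel and Pao \cite{Fintushel,Pao}, combined with the three-dimensional
Poincar\'e conjecture. It states that a simply connected four-manifold with a
nontrivial smooth circle action is diffeomorphic to a connected sum of copies of
$\Sp^4$, $\CP$, $\CPb$ and $\Sp^2\times\Sp^2$. We need only the following
special case.

\begin{lemma}\label{lem:fintushel}
Let $M$ be simply connected, with a nontrivial smooth circle action and a
negative definite intersection form of rank $m$. Then $M$ is diffeomorphic to
$m\CPb$.
\end{lemma}

\subsection{Blocks with Taub--NUT and Taub-bolt pieces}

Let $\theta_0$ be the standard connection form of the Hopf bundle
$\Sp^3\to\Sp^2$, with integral $2\pi$ on each fiber, and let $g_{\Sp^2}$ be the
unit round metric. Put $n=\eps/4$ and consider, for $r>r_0$,
\begin{equation}\label{eq:taub}
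 \frac{dr^2}{U(r)}+(r^2-n^2)g_{\Sp^2}+\eps^2U(r)\theta_0^2,
 \qquad U(r)=\frac{r^2-2\mu r+n^2}{r^2-n^2}.
\end{equation}
For $\mu=r_0=n$ this extends to the Taub--NUT metric on $\C^2$. For $\mu=5n/4$
and $r_0=2n$ it extends to the Taub-bolt metric on the total space of the Hopf
line bundle, that is, on a punctured complex projective plane. Both are smooth,
$U(2)$-invariant and Ricci-flat \cite{EGH,Page}. In both cases the compact region
$\{r\leq1\}$ has volume $O(\eps)$. On $\{1\leq r\leq2\}$ we have $U\to1$ smoothly
as $\eps\to0$.

\begin{proposition}\label{prop:taub}
The manifolds $\Sp^4$, $\CPb$, $\CP\#\CPb$, $2\CPb$ and $3\CPb$ are blocks of
type~\textup{I}. The block $\Sp^4$ is periodic.
\end{proposition}

\begin{proof}
\textit{Step 1.} Consider the circle bundle
\[
 \varpi:Q=[0,1]\times\Sp^3\longrightarrow Y=[0,1]\times\Sp^2.
\]
Fix a metric $h$ on $Y$ which, on a collar of each boundary component, is the
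Euclidean shell $dr^2+r^2g_{\Sp^2}$, $1\leq r\leq2$, with the boundary at $r=1$.
We also require that $h$ contain an isometric copy of $B$ away from the collars.
Fix a connection form $\theta$ which equals $\theta_0$ over the collars and
$d\phi$ in a trivialization over $B$.

To each boundary component of $Q$ attach the region $\{r\leq1\}$ of one of the
metrics \eqref{eq:taub}, by the identity of $\Sp^3$. Over each collar use a
fixed cutoff in $r$ to pass from \eqref{eq:taub} to $h+\eps^2\theta^2$. By
Lemma~\ref{lem:thin}, the metric on $Q$ has bounded curvature and volume
$O(\eps)$. The attached regions are Ricci-flat, so \eqref{eq:I} holds.

With two Taub--NUT regions we obtain $\Sp^4$, and with one region of each kind a
complex projective plane. With two Taub-bolt regions we obtain the double of the
Hopf disc bundle, which is $\CP\#\CPb$. These manifolds are simply connected, so
$\varpi^{-1}(B)$ is an $\eps$-tube.

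Since $Q$ is simply connected, its unique spin structure is the one pulled back
from $Y$ through the splitting $TQ=\R\oplus\varpi^*TY$. A parallel frame along
the core is the pullback of a single frame. Hence the tube in $\Sp^4$ is
periodic.

\medskip
\textit{Step 2.} The metric just constructed on $\Sp^4$ is invariant under the
suspension of the Hopf action, whose fixed points are the two Taub--NUT centers
$p_\pm$. For $q\in\{2,4\}$, take the metric with parameter $q\eps$ and divide by
$\Z_q\subset\Sp^1$. The orbifold $\Sp^4/\Z_q$ satisfies \eqref{eq:I}, and it
contains an isometric copy of $(\Sp^1\times B,\eps^2d\phi^2+g_0)$.

At each of $p_\pm$ we have $U(2)$-equivariant normal coordinates $(z,w)\in\C^2$.
They induce opposite orientations on $\Sp^4$. We use $(z,w)$ at $p_+$ and
$(z,\bar w)$ at $p_-$ as oriented coordinates.

If $q=2$, both points are modelled on $\C^2/\{\pm1\}$, and we insert $N_1$ at
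each of them. If $q=4$, the generator acts as $\diag(i,i)$ at $p_+$ and as
$\diag(i,-i)$ at $p_-$. In this case we insert $N_0$ at $p_+$ and $N_3$ at
$p_-$. We apply Lemma~\ref{lem:ale} with $\eta\leq\eps$. Since the Ricci tensor
vanishes at $p_\pm$, condition \eqref{eq:I} holds on the resulting manifold
$X_q$.

\medskip
\textit{Step 3.} By van Kampen's theorem $X_2$ is simply connected. So is $X_4$,
because $\pi_1(N_0)$ is generated by a loop in the end and $N_3$ is simply
connected. In particular, both manifolds have $\eps$-tubes. Moreover
\[
 \chi(X_2)=2+2=4,\qquad \chi(X_4)=1+4=5.
\]
Their second Betti numbers are therefore $2$ and $3$. The two copies of $N_1$ in
$X_2$, and the copy of $N_3$ in $X_4$, show that the intersection forms are
negative definite.

Finally, the circle $\diag(e^{is},e^{-is})\subset SU(2)$ acts smoothly on
$\Sp^4$ and commutes with $\Z_q$. In the oriented coordinates it lies in $SU(2)$
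at $p_+$, and it is diagonal at both points. Hence its action extends over the
inserted spaces. Lemma~\ref{lem:fintushel} gives $X_2\cong2\CPb$ and
$X_4\cong3\CPb$.
\end{proof}

\subsection{Blocks of Kummer type}

Let $Y$ be a closed, connected, oriented three-manifold, and let $\sigma$ be a
smooth involution of $Y$ with finite, nonempty fixed set. At a fixed point
$d\sigma=-\mathrm{Id}$, so $\sigma$ reverses the orientation. Thus
\[
 \iota(\phi,y)=(-\phi,\sigma(y))
\]
preserves the orientation of $\Sp^1\times Y$, and the singular points of the
quotient are modelled on $\C^2/\{\pm1\}$. Let $K(Y,\sigma)$ be the manifold
obtained by inserting $N_1$ at each of them.

\begin{proposition}\label{prop:kummer}
The manifold $K(Y,\sigma)$ is a block of both types, and it satisfies
$2\chi+3\tau=0$. In particular, $K3$ and $4\CPb$ are blocks of both types. The
block $K3$ is periodic.
\end{proposition}

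\begin{proof}
Choose a $\sigma$-invariant metric $h$ on $Y$ which contains an isometric copy
of $B$ disjoint from its image under $\sigma$. The metric $\eps^2d\phi^2+h$
descends to the quotient, with bounded curvature and volume $O(\eps)$. Apply
Lemma~\ref{lem:ale} with $\eta\leq\eps$. On the copies of $N_1$ we have $\Ric=0$
and $W^+=0$. Elsewhere the curvature is bounded, and the total volume is
$O(\eps)$. Thus \eqref{eq:I} and \eqref{eq:II} hold for the same metrics.
Letting $\eps\to0$ in \eqref{eq:FW} gives $2\chi+3\tau=0$.

It remains to see that the circles $\Sp^1\times\{y\}$ become null-homotopic. Let
$V\subset Y$ be an invariant closed ball about a fixed point, and let
$D\subset K(Y,\sigma)$ be the resolution of $(\Sp^1\times V)/\iota$. The regular
part of this quotient has fundamental group $\Z_2*\Z_2$, generated by the links
of the two singular points. Both generators are killed in $N_1$. So $D$ is
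simply connected, and the claim follows. Note also that
$\chi(D)=\frac12(0-2)+2\cdot2=3$.

For $Y=\T^3$ and $\sigma=-\mathrm{Id}$, with $h$ flat and sufficiently large, we
obtain the Kummer surface of a flat complex torus. The parallel holomorphic
two-form of the torus extends to a trivialization of the canonical bundle of
$K3$. This reduces the structure group to $SU(2)$, which determines the spin
structure. A suitable parallel frame along the core is a loop in the
$SU(2)$-bundle. Hence the tube is periodic.

For $Y=\Sp^3\subset\R\times\R^3$ and $\sigma(x_0,x')=(x_0,-x')$, the manifold
$K(Y,\sigma)$ is the union of two copies of $D$. It is simply connected, has
$\chi=6$, and contains four disjoint copies of $N_1$. Its intersection form is
thus negative definite of rank four. Take $h$ round near the fixed points. The
rotations of $x'$ about an axis act as $\diag(1,e^{is})$ in suitable oriented
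normal coordinates at each singular point, so they extend to the resolution. By
Lemma~\ref{lem:fintushel}, $K(\Sp^3,\sigma)\cong4\CPb$.
\end{proof}

\section{Standard four-manifolds: collapse and rigidity}\label{sec:main}

Throughout this section $M$ is oriented so that $\tau(M)\leq0$. Then
$\delta(M)=2\chi+3\tau$, and explicitly
\begin{align*}
 \delta(j\CP\#k\CPb)&=5j+4-k\qquad(j\leq k),\\
 \delta\bigl(aK3\#b(\Sp^2\times\Sp^2)\bigr)&=4(b+1-a).
\end{align*}

\begin{proposition}\label{prop:all}
Every standard four-manifold with $\delta\geq0$ is a block of type~\textup{I}.
\end{proposition}

\begin{proof}
Let $M=j\CP\#k\CPb$ with $j<k\leq5j+4$. Since $0<k-j\leq4(j+1)$, we can write
\[
 k-j=m_0+\dots+m_j,\qquad 0\leq m_i\leq4,\qquad m_0\geq1.
\]
Each $m_i\CPb$ is a block of type~I, by Propositions~\ref{prop:taub}
and~\ref{prop:kummer}. Start from $m_0\CPb$ and apply Lemma~\ref{lem:sum}(i) $j$
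times. We obtain the block
\[
 (k-j)\CPb\,\#\,j(\CP\#\CPb)=M.
\]
If $j=k\geq1$, start from $\CP\#\CPb$ and apply Lemma~\ref{lem:sum}(i) with
$j-1$ copies of $\Sp^4$.

Finally, let $M=aK3\#b(\Sp^2\times\Sp^2)$ with $a\leq b+1$; this includes
$\Sp^4$. Take $a$ copies of $K3$ and $b+1-a$ copies of $\Sp^4$. These $b+1$
blocks are periodic, and $b$ applications of Lemma~\ref{lem:sum}(ii) give $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
If $\delta(M)\geq0$, apply Proposition~\ref{prop:all}. Conversely, collapse with
bounded Ricci curvature gives $\inf\cF_0^2=0$, and then $\delta(M)\geq0$ by
\eqref{eq:lower}.
\end{proof}

To cross the Hitchin--Thorpe line we argue as in \cite{LeBrun04}. Let
$\mathcal A$ be the class of oriented four-manifolds $X$ such that
\[
 \inf_g\int_X\bigl(|W_g^+|^2+S_g^2\bigr)\dv_g=0.
\]

\begin{lemma}\label{lem:A}
The class $\mathcal A$ contains every block of type~\textup{I} with
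$2\chi+3\tau=0$. It is closed under connected sums and under $X\mapsto X\#\CPb$.
If $X\in\mathcal A$ and $t>-1/3$, then
\[
 \inf_g\cF_t^2(g)=-8\pi^2(2\chi+3\tau)(X).
\]
\end{lemma}

\begin{proof}
Under \eqref{eq:I}, both $\cF_0^2(g_\eps)$ and $\int S_{g_\eps}^2$ tend to zero.
If $2\chi+3\tau=0$, then \eqref{eq:FW} gives $\int|W_{g_\eps}^+|^2\to0$.

For the second assertion, fix metrics on the summands and apply
Lemma~\ref{lem:ale} to the neck or to the Burns metric. On these spaces $S=0$
and $W^+=0$. Each annulus contributes at most $(|\Riem_g|(p)+\eta)^2\eta$ to
$\int|\Riem|^2$, and this tends to zero with $\eta$. The last assertion follows
from \eqref{eq:FW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inf}]
If $\delta(M)\geq0$, the metrics of Proposition~\ref{prop:all} satisfy
$\cF_t^2(g_\eps)\to0$. Together with \eqref{eq:lower}, this proves
\eqref{eq:inf} for $t\geq-1/4$.

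If $\delta(M)\leq0$, then $M$ has one of the forms
\begin{gather*}
 \bigl(j\CP\#(5j+4)\CPb\bigr)\,\#\,(k-5j-4)\CPb,\\
 \bigl((b+1)K3\#b(\Sp^2\times\Sp^2)\bigr)\,\#\,(a-b-1)K3.
\end{gather*}
In each case the first summand is a block of type~I with $2\chi+3\tau=0$, and so
is $K3$. By Lemma~\ref{lem:A}, $M\in\mathcal A$ and \eqref{eq:inf} holds for all
$t>-1/3$. The formula for $\cR^2$ follows from \eqref{eq:R}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:optimal}]
By \eqref{eq:R} and Theorem~\ref{thm:inf}, a metric $g$ is optimal if and only if
\[
 \cF_{-1/4}^2(g)=8\pi^2\max\{0,-\delta(M)\}.
\]
If $\delta(M)\geq0$, this means $E_g=0$, by \eqref{eq:FE}. If $\delta(M)\leq0$,
it means $W_g^+=0$ and $S_g=0$, by \eqref{eq:FW}.

A simply connected manifold with a scalar-flat anti-self-dual metric is
homeomorphic to one of the manifolds listed in (ii), and each of those carries
such a metric \cite{LeBrun04,RS,LM}. A standard manifold is determined by its
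intersection form, so the proof is complete.
\end{proof}

\section{The remaining functionals: hyperbolic examples}\label{sec:hyperbolic}

Let $\tau(M)\leq0$ and $-1/3<t<-1/4$, and set $\kappa=-3(4t+1)\in(0,1)$. By
\eqref{eq:FE} and \eqref{eq:FW},
\begin{equation}\label{eq:lower2}
 \cF_t^2=(1-\kappa)\cF^2_{-1/4}+\kappa\cF^2_{-1/3}
 \geq-8\pi^2\kappa\,\delta(M)=24\pi^2(4t+1)\,\delta(M).
\end{equation}
The difference between the two sides is
$(1-\kappa)\int|E|^2+\kappa\int|W^+|^2$. Hence \eqref{eq:lower2} is sharp on
every block of type~II.

We need one more block of this type. It comes from the following theorem of
Ivan\v si\'c \cite{Iv1,Iv2}; see also \cite{Martelli}. \emph{There is an
orientable, complete hyperbolic four-manifold of finite volume, with five cusps
of cross-section $\T^3$, from which the standard smooth $\Sp^4$ is obtained by
truncating the cusps and attaching five copies of $D^2\times\T^2$.} Every
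diffeomorphism of $\T^3$ is isotopic to an affine one \cite{Waldhausen}, so we
may take the attaching maps to be affine.

\begin{proposition}\label{prop:sphere}
The sphere $\Sp^4$ is a block of type~\textup{II}. Its tubes can be chosen
periodic, and they can also be chosen antiperiodic.
\end{proposition}

\begin{proof}
\textit{Step 1.} Let $G$ and $G'$ be translation-invariant metrics on $\T^3$, of
volume at most $v$. We claim that the cylinders $dr^2+G$ and $dr^2+G'$ can be
joined by a metric on a product of $\T^3$ with an interval such that
$\int|\Riem|^2\leq Cv$, where $C$ is universal.

On $[0,L]\times\T^3$ consider $dr^2+e^{-2\psi(r)}G$, where $\psi(0)=0$. We let
$\psi'$ pass from $0$ to $1$ on $[0,1]$, equal $1$ on $[1,L-1]$, and return to
$0$ on $[L-1,L]$, with fixed monotone profiles vanishing near $0$ and $L$. The
curvature depends only on $\psi'$ and $\psi''$, so it is universally bounded.
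The volume is at most $v\int_0^Le^{-3\psi}dr\leq Cv$. Do the same for $G'$.

Join the two small ends by $dr^2+e^{-2\psi(L)}G_r$, $0\leq r\leq1$, where $G_r$
is a fixed path of translation-invariant metrics from $G$ to $G'$, constant near
its endpoints. This metric is locally isometric to $dr^2+G_r$, by a dilation of
the torus coordinates. Its curvature is therefore independent of $L$, while its
volume tends to zero as $L\to\infty$. The claim follows.

\medskip
\textit{Step 2.} Truncate each cusp at a cross-section of volume at most $\eps$,
and make the warping function constant over a further interval of length one.
On each $D^2\times\T^2$ take the product of a fixed rotationally symmetric
metric on $D^2$, cylindrical near the boundary, and a flat torus of area $\eps$.
These regions have bounded curvature and volume $O(\eps)$, and their boundary
tori have volume $O(\eps)$. Connect them by Step~1.

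In one of the five cusps, apply Step~1 twice, so as to pass through the flat
cylinder
\[
 \bigl([0,3]\times\T^3,\ dr^2+\eps^2d\phi_1^2+d\phi_2^2+d\phi_3^2\bigr).
\]
Here $\phi_1,\phi_2,\phi_3$ are the angular coordinates associated with an
arbitrary basis of $H_1(\T^3;\Z)$. This cylinder contains an $\eps$-tube whose
core is the first basis vector. The resulting metric on $\Sp^4$ is hyperbolic
outside a region on which $\int|\Riem|^2=O(\eps)$. Thus \eqref{eq:II} holds.

\medskip
\textit{Step 3.} Comparing the spin structure of $\Sp^4$ with the
translation-invariant framing of the cylinder gives a homomorphism
$H_1(\T^3;\Z)\to\Z_2$. The tube is periodic exactly when its core lies in the
kernel. The homomorphism is nonzero on $\partial D^2\times\{\mathrm{pt}\}$,
since along this circle the framing makes one full turn relative to a framing of
$D^2\times\T^2$. Its kernel contains a primitive vector, as does the kernel of
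any homomorphism $\Z^3\to\Z_2$. Both kinds of tube therefore occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
Orient $M$ so that $\tau(M)\leq0$. By \eqref{eq:lower2}, it suffices to show
that $M$ is a block of type~II. If $M$ is spin, repeat the last paragraph of the
proof of Proposition~\ref{prop:all} with the periodic blocks $K3$ and $\Sp^4$ of
type~II.

Otherwise $M=j\CP\#k\CPb$, with $k-j=4q$ and $0\leq q\leq j$. If $q\geq1$, apply
Lemma~\ref{lem:sum}(i) to $q$ copies of $4\CPb$ and $j+1-q$ copies of $\Sp^4$.
If $q=0$, then $j\geq1$. Lemma~\ref{lem:sum}(iii), applied to two spheres, shows
that $\CP\#\CPb$ is a block of type~II. Now apply Lemma~\ref{lem:sum}(i) with
$j-1$ further spheres.
\end{proof}

\begin{remark}\label{rem:error}
Let $M$ be standard, with $\delta(M)>0$ and $\tau(M)\leq0$ not divisible by four.
Then $M=M'\#m\CPb$, where $1\leq m\leq3$ and $M'$ satisfies the hypotheses of
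Theorem~\ref{thm:hyperbolic}, with $\tau(M')\leq0$ and $\delta(M')=\delta(M)+m$.
By \eqref{eq:FE} and \eqref{eq:FW}, the metrics of type~II on $M'$ satisfy
$\int S^2\to96\pi^2\delta(M')$. Inserting $m$ Burns metrics and using
\eqref{eq:FW} on $M$, we find
\[
 0\leq\inf_g\cF_t^2(g)-24\pi^2(4t+1)\delta(M)\leq32\pi^2m(3t+1)<24\pi^2
\]
for $-1/3<t<-1/4$.
\end{remark}

\section{Arbitrary fundamental groups}\label{sec:stable}

We first realize every group on the Hitchin--Thorpe line.

\begin{proposition}\label{prop:group}
Every finitely presented group $\Pi$ is the fundamental group of an inessential
block $Z$ of type~\textup{I} with $(2\chi+3\tau)(Z)=0$.
\end{proposition}

\begin{proof}
Take a presentation of $\Pi$ with $d$ generators and $s\geq1$ relators.
Represent the relators by disjoint knots in the connected sum of $d$ copies of
$\Sp^1\times\Sp^2$, and let $Y_0$ be the exterior of this link. Let $\widehat Y$
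be obtained from $Y_0$ by attaching a cone on each boundary torus. It is a
three-dimensional complex with fundamental group $\Pi$.

In $\T^3=\Sp^1\times\T^2$ take a circle $c=\Sp^1\times\{p\}$ with $p\neq-p$. Let
$T_0$ be the complement of two disjoint open tubular neighborhoods of $c$ and
$-c$, exchanged by $-\mathrm{Id}$. Take two copies of $Y_0$, with opposite
orientations, and join each pair of corresponding boundary tori by a copy of
$T_0$. Choose the gluing maps compatibly with the orientations and with
$-\mathrm{Id}$. We obtain a closed oriented three-manifold $Y$, with an
involution $\sigma$ which exchanges the copies of $Y_0$ and equals
$-\mathrm{Id}$ on each copy of $T_0$.

By Proposition~\ref{prop:kummer}, $Z=K(Y,\sigma)$ is a block of type~I with
$2\chi+3\tau=0$. By construction,
\[
 Z=(\Sp^1\times Y_0)\cup Z_1\cup\dots\cup Z_s,
\]
where each $Z_i$ is the exterior of a regular fiber $F$ of the Kummer fibration
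$K3\to\T^2/\{\pm1\}$. Since $K3$ is simply connected, $\pi_1(Z_i)$ is normally
generated by a meridian of $F$. The proper transform of
$(\{0\}\times\T^2)/\{\pm1\}$ is a sphere meeting $F$ transversely in one point.
Hence the meridian is null-homotopic, and $Z_i$ is simply connected.

Since cones are contractible, the projection $\Sp^1\times Y_0\to Y_0$ extends to
a map $Z\to\widehat Y$ which sends each $Z_i$ into the corresponding cone. By van
Kampen's theorem, $\pi_1(Z)$ is the quotient of $\Z\times\pi_1(Y_0)$ by the
normal closure of the boundary subgroups. Thus the map induces an isomorphism
$\pi_1(Z)\cong\Pi$. The classifying map of $Z$ then factors up to homotopy
through the three-dimensional complex $\widehat Y$, so $Z$ is inessential.
\end{proof}

We also use Kreck's stable classification \cite{Kreck}, in the following form
(see also \cite{KPT}). \emph{Let two four-manifolds have fundamental groups
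identified with $\Pi$, and suppose that their fundamental classes have the same
image in $H_4(\Pi;\Z)$. Then they become diffeomorphic, preserving the
orientation, after connected sums of each with suitable numbers of copies of
$\CP$ and $\CPb$.}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
For any $X$ write $X_{j,k}=X\#j\CP\#k\CPb$. It suffices to treat the pairs
$(j,k)$ with $\tau(M_{j,k})\leq0$. The others are covered by applying the
argument to $M$ with the opposite orientation.

Let $Z$ be given by Proposition~\ref{prop:group} for $\Pi=\pi_1(M)$. By Kreck's
theorem there are integers $j_0,k_0$ such that, for all large $j$ and $k$,
\[
 M_{j,k}\cong Z_{u,v},\qquad u=j+j_0,\quad v=k+k_0.
\]
Choose $n_0$ so large that this holds for $j,k\geq n_0$, with $u,v\geq2$ and
$4v\geq|\tau(Z)|$. Since $\tau(Z_{u,v})\leq0$, we have
\[
 u\leq v+|\tau(Z)|\leq5v,\qquad \delta(Z_{u,v})=(2\chi+3\tau)(Z_{u,v})=5u-v.
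\]

Suppose that $v\leq5u$. The standard manifold $X=(u-1)\CP\#(v-1)\CPb$ satisfies
\[
 (2\chi+3\tau)(X)=5u-v\geq0,\qquad (2\chi-3\tau)(X)=5v-u\geq0.
\]
It is a block of type~I by Proposition~\ref{prop:all}. Lemma~\ref{lem:sum}(i),
applied to $X$ and $Z$, shows that $Z_{u,v}$ is a block of type~I as well. Hence
$Z_{u,v}$ collapses with bounded Ricci curvature, and $\inf\cF_t^2=0$ for
$t\geq-1/4$.

Suppose that $v\geq5u$. By the preceding paragraph, $Z_{u,5u}$ is a block of
type~I with $2\chi+3\tau=0$. Lemma~\ref{lem:A} gives $Z_{u,v}\in\mathcal A$, so
\[
 \inf_g\cF_t^2(g)=8\pi^2(v-5u)\qquad\text{for every }t>-1/3.
\]
If $v>5u$ this number is positive, and $Z_{u,v}$ does not collapse with bounded
Ricci curvature. In both cases the formula for $\cR^2$ follows from
\eqref{eq:R}.
\end{proof}

\section*{Use of artificial intelligence}
This manuscript, including its proofs, was written by Claude (Anthropic).

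\end{document}
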